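\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bj}{\mathbf j}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
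\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{A $p$-adic Chowla--Selberg formula for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The averaged Colmez formula expresses the mean Faltings height of the abelian varieties with complex multiplication by a field $E$ as the logarithmic derivative of an $L$-function at $0$. We prove its $p$-adic counterpart for every CM field $E$ and every prime $p$, including $2$, at which the Deligne--Ribet $L$-function has no exceptional zero. The $p$-adic height is defined by crystalline periods. The result extends the formula of Ogus for imaginary quadratic fields, and it is complementary to the Gross--Stark formula. The proof compares the complex and $p$-adic uniformizations of one Shimura curve with the complex and $p$-adic derivatives of one Eisenstein series.
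\end{abstract}

\section{Introduction}\label{Sintro}

The \emph{Chowla--Selberg formula} computes the periods of an elliptic curve with complex multiplication from the derivative at $0$ of a Dirichlet $L$-function. Colmez \cite{Cz} conjectured an extension to all CM abelian varieties, which can be read either as a product formula for periods or as a formula for Faltings heights. It was proved for abelian CM fields by Colmez and Obus \cite{Ob}. For a general CM field it is known on average. Let $E$ be a CM field, $F$ its maximal totally real subfield, $d=[F:\Q]$, and $\eta$ the quadratic character of $E/F$. By \cite{AGHM} and \cite[Theorem 1.1]{YZ},
\begin{equation}\label{Ereal}
\frac1{2^d}\sum_\Phi h_\infty(\Phi)=-\frac12\frac{L'(0,\eta)}{L(0,\eta)}-\frac14\log(d_{E/F}d_F).
\end{equation}
Here $\Phi$ runs over the CM types of $E$, $h_\infty(\Phi)$ is the Faltings height of an abelian variety of type $(O_E,\Phi)$, the $L$-function has no archimedean factors, $d_F$ is the discriminant of $F$, and $d_{E/F}$ is the norm of the relative discriminant.

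The proof in the abelian case goes through the Frobenius and inertia actions on the de Rham cohomology of Fermat curves, and it uses only the valuations of the matrix entries. The entries themselves are values of the $p$-adic gamma function \cite{Cm}. From this Ogus \cite{Og} obtained a $p$-adic Chowla--Selberg formula for imaginary quadratic fields, and by \cite{FG} the gamma values in it compute the derivative at $0$ of a $p$-adic $L$-function. Kashio and Yoshida \cite{KY} and Kashio \cite{Ka} conjectured relations of this kind over any totally real field, where no substitute for the Fermat curves is known.

Let $L_p(s)$ be the Deligne--Ribet $p$-adic $L$-function of $\eta$. If a prime of $F$ above $p$ splits in $E$, then $L_p(0)=0$, and $L_p'(0)$ is given by the Gross--Stark formula, proved in \cite{DDP}, \cite{DKV}. If no such prime splits, then $L_p(0)\neq0$. To our knowledge, no geometric formula for $L_p'(0)$ was known in this case for a non-abelian field $E$. We give one for all $E$.

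When no prime above $p$ splits, an abelian variety $A$ with multiplication by $O_E$ has supersingular reduction, and the reduction has an $E$-antilinear self-isogeny $J$. This $J$ acts on de Rham cohomology. Using it in place of complex conjugation, and $\log_p$ in place of $\log$, turns the definition of the Faltings height into that of a number $h_p(\Phi)\in\Q_p$. Our main theorem (Theorem \ref{Tmain}) is the identity
\begin{equation}\label{Epadic}
\frac1{2^d}\sum_\Phi h_p(\Phi)=-\frac12\frac{L_p'(0)}{L_p(0)}-\frac14\log_p(d_{E/F}d_F).
\end{equation}
The prime $p$ may be $2$, and it may ramify arbitrarily in $F$ and in $E$. If the Galois group permutes the CM types transitively, as it does for a generic CM field and for every non-biquadratic quartic one, then (\ref{Epadic}) determines each $h_p(\Phi)$ separately (Corollary \ref{Cweyl}). We do not prove Colmez's conjecture for individual CM types of a general CM field, nor its $p$-adic analogue.

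From Yuan and Zhang \cite{YZ} we take the reduction to pairs of nearby CM types, the Kodaira--Spencer map, and the idea of reading the height from the degenerate term of the Gross--Zagier kernel \cite{GZ}, \cite{YZZ}. Replacing holomorphic projection by ordinary projection goes back to Perrin-Riou \cite{PR}. Derivatives of $p$-adic families were matched with rigid analytic theta functions, or with cocycles of them, in \cite{DPV}, \cite{Da}, \cite{BDGR}; see also \cite{BH}. The use of endomorphisms of a supersingular reduction to define $p$-adic periods is in the spirit of \cite{An}, and complex and $p$-adic invariants are compared modulo algebraic numbers in \cite{Ka}.

The new point is to run the complex and the $p$-adic computations side by side, including their degenerate terms. The contributions of the finite primes to the two are the same rational combination of logarithms of primes. So we never have to evaluate them, and we need no intersection theory on integral models. Formula (\ref{Ereal}) identifies the combination at the end.

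In \S\ref{Snorms} we define $h_p$ and split it into contributions of eigenforms. In \S\ref{Sunif} we relate two such contributions to a cotangent vector on a Shimura curve, and in \S\ref{Sgreen} we express them by Green's functions. The proof of (\ref{Epadic}) is in \S\ref{Sfinish}. It uses one proposition on Eisenstein series, whose proof occupies \S\ref{Scomp}.

\subsection{Conventions}\label{Sconv}

Let $S$ be the set of primes of $F$ above $p$, and let $\Sigma$ be the union of $S$ and the real places. \emph{We assume throughout that no prime in $S$ splits in $E$.} We use Iwasawa's logarithm, so $\log_pp=0$. The function $L_p$ is characterized by $L_p(-n)=L^S(-n,\eta)$ for $n\ge0$ divisible by $2(p-1)$, where a superscript indicates removed Euler factors \cite{DR}. A hat denotes finite adeles, and a superscript $1$ denotes elements of (reduced) norm one. We write $N$ for norms and $\mu_E$ for the number of roots of unity in $E$.

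The letter $w$ stands for $\infty$ or $p$, with $\Qb_\infty=\C$ and $\log_\infty=\log$. The letter $\sigma$ denotes an embedding $\Qb\to\Qb_w$, called \emph{complex} or \emph{$p$-adic} accordingly. Put $\lg x=\log|x|$ on $\C^\times$. For nonzero $x$ in a finite extension $K$ of $\Q_p$, put
\[
\lg x=[K:\Q_p]^{-1}\log_pN_{K/\Q_p}(x).
\]
This homomorphism is Galois invariant, and continuous on each $K^\times$. If a function of $\sigma$ depends only on the restriction of $\sigma$ to a number field $H$, then $\av_\sigma$ denotes its mean over $\Hom(H,\Qb_w)$.

Let $\Lambda\subset\R\times\Q_p$ be the $\Q$-span of the pairs $(\log\ell,\log_p\ell)$ with $\ell$ prime. Two facts will be used constantly. The projection $\Lambda\to\R$ is injective. For $a\in\Qb^\times$, the complex and $p$-adic means $\av_\sigma\lg\sigma(a)$ form a pair in $\Lambda$. Finally, put
\[
\mathbf L=(\mathbf L_\infty,\mathbf L_p)=\bigl(L'(0,\eta)/L(0,\eta),\ L_p'(0)/L_p(0)\bigr).
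\]

\section{Norms on de Rham cohomology}\label{Snorms}

This section defines $h_p$ and reduces its computation modulo $\Lambda$ to eigenforms.

Let $A/\Qb$ be an abelian variety of dimension $d$ with an action of $O_E$, of type $\Phi\subset\Hom(E,\Qb)$. Choose a polarization whose Rosati involution $\dagger$ induces conjugation on $E$. Then $H^1_{dR}(A)$ is a sum of eigenlines $H^1(A)_\tau$. The polarization gives an algebraic pairing $\langle\ ,\ \rangle$, under which the lines for $\tau$ and $\bar\tau$ are dual.

Let $\sigma$ be $p$-adic, and let $\bar A/\overline{\mathbb F}_p$ be the reduction of $\sigma A$. Since no prime in $S$ splits, the Shimura--Taniyama formula shows that $\bar A$ is supersingular. So $\mathrm{End}^0(\bar A)$ is a central simple $\Q$-algebra with maximal subfield $E$. By Skolem--Noether there is a quasi-isogeny $J$ of $\bar A$ with $Ja=\bar aJ$ for all $a\in E$, unique up to $E^\times$. We have $J^\dagger J\in F^\times$ and $\deg J=N_{F/\Q}(J^\dagger J)$. By the comparison with crystalline cohomology \cite{BO}, quasi-isogenies of $\bar A$ act $\Qb_p$-linearly on $H^*_{dR}(\sigma A)$, compatibly with cup products and traces. The map $J^*$ exchanges the lines for $\tau$ and $\bar\tau$.

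If $\sigma$ is complex, let $J^*$ be complex conjugation on $H^*(\sigma A,\C)$, and put $J^\dagger J=\deg J=1$. In both cases define, for $0\ne\omega\in H^1(A)_\tau$ and $0\neq\alpha\in H^0(A,\Omega^d)$,
\begin{align*}
n_\sigma(\omega)&=\tfrac12\lg\langle\sigma\omega,J^*\sigma\omega\rangle-\tfrac14\lg\sigma\tau(J^\dagger J),\\
m_\sigma(\alpha)&=\tfrac12\lg\Tr(\sigma\alpha\cup J^*\sigma\alpha)-\tfrac14\lg\deg J .
\end{align*}
Here $\Tr$ is the algebraic trace, which over $\C$ is $(2\pi i)^{-d}\int$.

A \emph{$\sigma$-isogeny} from $A'$ to $A$ is an $E$-linear isomorphism $H_1(\sigma A',\Q)\to H_1(\sigma A,\Q)$ if $\sigma$ is complex, and an $E$-linear quasi-isogeny $\bar A'\to\bar A$ if $\sigma$ is $p$-adic. One exists whatever the types of $A$ and $A'$; in the $p$-adic case this is Skolem--Noether again.

\begin{lemma}\label{Lnorm}
\begin{enumerate}[(i)]
\item The numbers $n_\sigma(\omega)$ and $m_\sigma(\alpha)$ do not depend on $J$. Multiplying $\omega$ or $\alpha$ by a scalar $a$ adds $\lg\sigma(a)$ to them.
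\item If $\omega'\in H^1(A)_{\bar\tau}$ and $\langle\omega,\omega'\rangle=1$, then $n_\sigma(\omega')=-n_\sigma(\omega)$.
\item If $f$ is a $\sigma$-isogeny, then $n_\sigma(f^*\omega)=n_\sigma(\omega)+\frac12\lg\sigma\tau(f^\dagger f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in E^\times$ we have $\lg\sigma\tau(a)=\lg\sigma\tau(\bar a)$, because no place in $\Sigma$ splits in $E$. So replacing $J$ by $aJ$ changes the two terms of each definition by opposite amounts. The rest of (i) is clear. For (ii), write $J^*\omega=c\omega'$ and $J^*\omega'=c'\omega$. Computing $\langle J^*\omega,J^*\omega'\rangle$ gives $\lg(cc')=\lg\sigma\tau(J^\dagger J)$. For (iii), use $f^{-1}Jf$ on the source, and note that $f^*$ multiplies the pairing by $\sigma\tau(f^\dagger f)$.
\end{proof}

Choose a number field $H$ over which $A$ and its $O_E$-action are defined and $A$ extends to an abelian scheme $\mathcal A/O_H$. For $0\ne\alpha\in\omega_{\mathcal A}=H^0(\mathcal A,\Omega^d)$, put
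\begin{equation}\label{Eheight}
h_w(A)=\frac{\log_w[\omega_{\mathcal A}:O_H\alpha]}{[H:\Q]}-\av_{\sigma:\,H\to\Qb_w}m_\sigma(\alpha).
\end{equation}
By Lemma \ref{Lnorm}(i) this is independent of $\alpha$ and $H$. For $w=\infty$ it is the Faltings height, normalized as in (\ref{Ereal}).

Let $\bn(\Phi,\tau)\in(\R\times\Q_p)/\Lambda$ be the class of the pair of means $\av_\sigma n_\sigma(\omega)$, for $0\neq\omega\in H^1(A)_\tau$. Abelian varieties of the same type are $E$-isogenous. So by Lemma \ref{Lnorm} this class depends only on $\Phi$ and $\tau$.

\begin{lemma}\label{Lsplit}
We have $(h_\infty(A),h_p(A))\equiv-\sum_{\tau\in\Phi}\bn(\Phi,\tau)\pmod\Lambda$. Moreover $h_p(A)$ depends only on $\Phi$.
\end{lemma}

\begin{proof}
Take $\alpha=\bigwedge_{\tau\in\Phi}\omega_\tau$. The trace on $\bigwedge^{2d}H^1_{dR}(A)$ is a constant $c\in\Qb^\times$ times the Pfaffian of the pairing. Also $\sum_{\tau\in\Phi}\lg\sigma\tau(J^\dagger J)=\lg\deg J$. Hence $m_\sigma(\alpha)=\sum_{\tau\in\Phi}n_\sigma(\omega_\tau)+\frac12\lg\sigma(c)$, which gives the congruence. For two varieties of type $\Phi$, the pairs of heights therefore differ by an element of $\Lambda$. Its real component is zero by \cite[Th\'eor\`eme 0.3]{Cz}, so it is zero.
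\end{proof}

\section{Shimura curves}\label{Scurves}

Fix CM types $\Phi_1,\Phi_2$ with $\Phi_1\setminus\Phi_2=\{\tau\}$, and polarized abelian varieties $A_1,A_2$ of these types. Put $A=A_1\times A_2$. We view $F$ inside $\Qb$ by $\tau$, so that each $\sigma$ induces a place $v(\sigma)\in\Sigma$. Our goal is to compute $\bn(\Phi_1,\tau)+\bn(\Phi_2,\bar\tau)$.

\subsection{Uniformization}\label{Sunif}

For each $\sigma$, choose a $\sigma$-isogeny $f$ from $A_1$ to $A_2$. Let $j$ be the endomorphism of the homology, or of the reduction, of $\sigma A$ that is $f$ on the first factor and $-f^\dagger$ on the second. Let $a\in E$ act as $(a,\bar a)$. Then
\[
B_\sigma=E\oplus Ej,\qquad ja=\bar aj,\qquad j^2=-f^\dagger f,
\]
is a quaternion algebra over $F$, and $B_\sigma^1$ is the special unitary group. We scale $f$ so that $j$ is integral.

The same construction with adelic Tate modules gives a quaternion algebra $\B\supset\hat E$ over $\hat F$. For every $\sigma$ we have $B_\sigma\otimes\hat F^p=\B^p$ away from $p$, and for complex $\sigma$ this also holds at $p$. If $\sigma$ is complex, then $v(\sigma)$ is the only real place at which $B_\sigma$ splits. Multiplying the polarization of $A_2$ by a totally positive element of $O_F$, we arrange that \emph{$\B$ is ramified at every prime in $S$}.

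Fix one complex embedding and let $B_0$ be its quaternion algebra. Put $G=(\B^p)^1$. For a compact open $K\subset G$, let $Y_K$ be the quotient of the upper half plane by $B_0^1\cap K$. It is a projective curve with a model over $\Qb$, and $G$ acts on the tower of the $Y_K$. The tower has two standard descriptions. It is a connected component of the tower of Shimura curves of $B_0^\times$ with maximal level at $p$. Also, for small $K$, a finite \'etale cover of $Y_K$ is the component through $A$ of the moduli space of polarized abelian varieties with $O_E$-action and level structure prime to $p$. Let $P$ be the point of the tower given by $A$.

\begin{proposition}\label{Punif}
Let $v=v(\sigma)$ and $B=B_\sigma$. Then $B$ is split at $v$ and ramified at the other places of $\Sigma$. Let $\Omega$ be the complex or the Drinfeld upper half plane of $B_v$. There are Hecke equivariant isomorphisms
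\[
(\sigma Y_K)^{an}\cong B^1\backslash(\Omega\times G/K)=(B^1\cap K)\backslash\Omega
\]
that take $P$ to $(z_0,1)$, where $z_0$ is fixed by $E^1$.
\end{proposition}

\begin{proof}
For complex $\sigma$ this is the usual uniformization of the moduli space, applied to $\sigma A$.

Let $\sigma$ be $p$-adic. Let $B'$ be obtained from $B_0$ by interchanging the invariants at $v$ and at the split real place. The theorem of \v Cerednik and Drinfeld (\cite{Ce}, \cite{Va}, \cite{BZ}) identifies the Shimura curve of $B_0^\times$ of level $O_{\B_v}^\times U^v$, over $\C_p$, with
\[
B'^\times\backslash\bigl(\Omega\times\Z\times(\B^v)^\times/U^v\bigr),
\]
compatibly with Hecke operators away from $v$. Here $B'^\times$ acts on $\Z$ by the valuation of the norm at $v$. By Chevalley's theorem on congruence subgroups of $O_F^\times$, for a cofinal set of levels away from $p$ the connected components are quotients by groups of norm one. With strong approximation, this gives the stated isomorphisms with $B'$ in place of $B$. After conjugating the identification $B'\otimes\hat F^p=\B^p$, we may assume $P=(z_0,1)$. It remains to prove that $B'=B$ inside $\B^p$.

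Elements of $E^1$ are units at $p$, so they fix $P$. Hence they lie in $B'$ and fix $z_0$. Now put
\[
\gamma_t=(1+tj)(1-tj)^{-1}\in B^1\qquad(t\in F).
\]
When $t$ is close to $0$ at all primes in $S$, this is a prime-to-$p$ quasi-isogeny of $\bar A$ preserving all structures. Composing the identification of the special fiber of $\sigma A$ with $\gamma_t$ gives another deformation $P_t$ of $\bar A$. As a point of the tower it is the Hecke translate $P\gamma_t^{\pm1}$. As $t\to0$ we have $P_t\to P$ in the deformation space, since a sufficiently $p$-divisible endomorphism of $\bar A$ lifts modulo any given power of $p$.

Level structures prime to $p$ lift uniquely to deformations. So a small disc around $P$ in the deformation space maps compatibly to all the $\sigma Y_K$. Lift this map to $\Omega$ for one small $K$, sending $P$ to $z_0$. The same lift works for all smaller $K$, since two lifts of a disc to an \'etale cover that agree at a point are equal. Thus $(z_0,\gamma_t^{\pm1})=(z_t,1)$ in $B'^1\backslash(\Omega\times G)$ for some $z_t$. This says that $\gamma_t\in B'$ and $z_t=\gamma_t^{\mp1}z_0$. The $\gamma_t$ and $E^1$ generate $B$ over $F$, so $B=B'$.
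\end{proof}

Choose $\beta\in\Qb_w$ with $\beta^2=\sigma(j^2)$. Let $B$ act on $\mathbb P^1$, with coordinate $z$, by
\begin{equation}\label{Ematrix}
a+bj\mapsto\begin{pmatrix}a&b\beta\\ \bar b\beta&\bar a\end{pmatrix},
\end{equation}
using the embedding of $E$ above $v$ for which $z_0$ is the point $z=0$. For $\gamma=a+bj$ in $\cG=B_v^1\cong\SL_2(F_v)$, put
\[
\nu(\gamma)=-j^2N(b)=1-N(a).
\]
Then $\gamma\cdot0=b\beta/\bar a$. In the complex case $\Omega$ is the disc $|z|<1$. In the $p$-adic case its complement lies in the circle $|z|=1$.

Choose nonzero $\omega_1\in H^1(A_1)_\tau$ and $\omega_2\in H^1(A_2)_{\bar\tau}$. Let $\omega_2'\in H^1(A_2)_\tau$ be dual to $\omega_2$. Near $P$, trivialize the rank two bundle $H^1_\tau$ by the Gauss--Manin connection. Its Hodge line is spanned by $\omega_1+x\omega_2'$ for a function $x$ vanishing at $P$. By Kodaira--Spencer, $dx$ is a nonzero algebraic cotangent vector at $P$. Fix an algebraic local coordinate $u$ at $P$, on $Y_K$ for some small $K$, with $du=dx$ at $P$. Write $\sigma u=\kappa_\sigma z+O(z^2)$ on $\Omega$.

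\begin{proposition}\label{Pkappa}
We have $\kappa_\sigma\in\Qb_w^\times$ and $\lg\kappa_\sigma=n_\sigma(\omega_1)+n_\sigma(\omega_2)$.
\end{proposition}

\begin{proof}
The flat trivialization is given by Betti cohomology if $\sigma$ is complex, and by the crystalline cohomology of $\bar A$ if $\sigma$ is $p$-adic \cite{BO}. In both cases the Hodge line at $\gamma_t\cdot0$ is spanned by $(\gamma_t^{\pm1})^*\omega_1$; in the $p$-adic case this follows from the description of $P_t$ above. Write $j^*\omega_1=\beta_1\omega_2'$. At the point $\gamma_t\cdot0$, as $t\to0$, we get $x\sim\pm2t\beta_1$ and $z\sim2t\beta$. So $\kappa_\sigma=\pm\beta_1/\beta$. Lemma \ref{Lnorm} gives $\lg\beta_1-n_\sigma(\omega_2)=n_\sigma(\omega_1)+\lg\beta$.
\end{proof}

\subsection{Green's functions}\label{Sgreen}

Write $\B=\hat E\oplus\hat E\bj$ with $\bj a=\bar a\bj$. We can choose $\bj$, and a finite set $T$ of nonsplit primes containing $S$ and the primes ramified in $E$, so that $\bj^2$ is integral everywhere and is a unit outside $T$. Put $\epsilon_\fl=\eta_\fl(-\bj^2)$ at finite places and $\epsilon_v=1$ at real places. Then $\epsilon_\fl=1$ outside $T$. Reciprocity for $B_0$ gives
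\begin{equation}\label{Esign}
\prod_{\fl\in T}\epsilon_\fl=-1.
\end{equation}
For $B_\sigma$, the local sign $\eta(-j^2)$ agrees with $\epsilon$ at every place except $v(\sigma)$.

Let $\xi$ run over representatives of the finite group $E^1\backslash\hat E^1/\hat O_E^1$. Let $K_\xi\subset G$ be the group of norm one elements in the prime-to-$p$ part of the order $\hat O_E+\hat O_E\,\xi\bj$. Put $Y_\xi=Y_{K_\xi}$.

Fix a prime $\fq\notin T$ that is inert in $E$ and prime to the different of $F$. Let $q=N\fq$, and let $\varpi$ be a uniformizer. At $\fq$ all the orders above are the same copy of $M_2(O_\fq)$. Let $\cH$ be the spherical Hecke algebra of $\SL_2(F_\fq)$ over $\Q$. It has as a basis the characteristic functions $\phi_n$ of $\SL_2(F_\fq)\cap\varpi^{-n}M_2(O_\fq)$ for $n\ge0$, and
\begin{equation}\label{Ehecke}
\phi_1\phi_n=\phi_{n+1}+q\phi_n+q^2\phi_{n-1}\qquad(n\ge1).
\end{equation}
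So $\cH=\Q[\phi_1]$. For $\phi\in\cH$, let $\phi^\xi$ be the function on $G$ that is $\phi$ at $\fq$ and the characteristic function of $K_\xi$ elsewhere. Put
\[
r(\phi)=\sum_{a\in E^1}\phi^\xi(a)=\mu_E\,\phi(1).
\]
The bilinear form $r(\phi\phi')$ is diagonal and nondegenerate in the basis of double cosets. Therefore \emph{$r$ does not vanish on any nonzero ideal of $\cH$ or of $\cH\otimes\Q_p$}.

For complex $\sigma$, put $g_s(x)=\int_1^\infty(1+xt)^{-1-s}\,dt/t$, so that $g_0(x)=\log(1+1/x)$. For $p$-adic $\sigma$, put
\[
\Xi_k=\{\gamma\in\cG:\nu(\gamma)\in p^{-2k}O_v\},\qquad D=\{a+bj\in\cG: a-1,\ b\in pO_{E_v}\}.
\]
The compact sets $\Xi_k$, for $k\ge0$, exhaust $\cG$ and are bi-invariant under the compact open subgroup $D$. Define
\begin{equation}\label{EG}
G_{\sigma,\xi}(\phi)=
\begin{cases}
\displaystyle-\frac12\lim_{s\to0^+}\sum_{\gamma\in B^1\setminus E}\phi^\xi(\gamma)\,g_s(|\nu(\gamma)|_v)&\sigma\text{ complex},\\[3mm]
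\displaystyle\ \ \frac12\lim_{k\to\infty}\sum_{\gamma\in(B^1\cap\,\Xi_k)\setminus E}\phi^\xi(\gamma)\lg\sigma\nu(\gamma)&\sigma\ p\text{-adic},
\end{cases}
\end{equation}
whenever the limit exists.

Choose a number field $H$ over which the curves $Y_\xi$, the correspondences $\phi_1$, the point $P$ at the level of $u$, and $u$, $\omega_1$, $\omega_2$ are defined. We take that level inside every $K_\xi$. Fix one extension $\sigma$ of each embedding of $H$ in $\C$ or $\Qb_p$, and use only these from now on. Let $G_w(\phi)$ be the mean of $G_{\sigma,\xi}(\phi)$ over $\xi$ and over $\sigma:\Qb\to\Qb_w$. Let $n_w$ be the mean of $n_\sigma(\omega_1)+n_\sigma(\omega_2)$. Put $\mathbf G=(G_\infty,G_p)$ and $\bn=(n_\infty,n_p)$.

\begin{proposition}\label{Pgreen}
For all $\phi$ in some nonzero ideal of $\cH$, the limits (\ref{EG}) exist and $\mathbf G(\phi)-r(\phi)\bn\in\Lambda$.
\end{proposition}

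\begin{proof}
Write $\Gamma=B^1\cap K_\xi$, a discrete cocompact subgroup of $\cG$. The algebra $\cH$ acts on functions on $\Gamma\backslash\cG$ by $(\phi\psi)(x)=\sum_{\gamma\in\Gamma\backslash B^1}\phi^\xi(\gamma)\psi(\gamma x)$. Choose a nonzero $Q\in\Z[\phi_1]$ that kills the Jacobians of the $Y_\xi$ and, for each $p$-adic $\sigma$, the functions on the finite sets $\Gamma\backslash\cG/D$. By linearity it suffices to treat $\phi=\phi'\phi''$, where $\phi'$ and $\phi''$ are multiples of $(\phi_1-\deg\phi_1)Q$ in $\Z[\phi_1]$.

The divisor $2\phi''(P)$ on $Y_\xi$ is principal. Let $f''$ be a function over $H$ with this divisor. Its pullback to $\Omega$ has divisor $\sum_{\gamma\in B^1}\phi''^\xi(\gamma)[\gamma\cdot0]$. Let $f=\phi'f''$, where $\phi'$ acts multiplicatively. Since $\deg\phi'=0$, scaling $f''$ does not change $f$. With $r=r(\phi)$, the expansion of $f$ at $P$ begins $C_\xi u^r$ for some $C_\xi\in H^\times$. We claim that
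\begin{equation}\label{Elead}
G_{\sigma,\xi}(\phi)=\lg\bigl(\sigma(C_\xi)\kappa_\sigma^r\bigr).
\end{equation}
By Proposition \ref{Pkappa}, this proves the proposition. We drop $\xi$ from the notation.

\emph{The complex case.} We have $|\nu(x)|=\sinh^2(\rho/2)$, where $\rho$ is the hyperbolic distance from $0$ to $x\cdot0$. Let $Q_s$ be the Legendre function. The sum of $2Q_s(\cosh\rho)$ over $\Gamma$ is the resolvent kernel. It has a simple pole at $s=0$ with constant residue, and its constant term is a Green's function with singularity $-\log|z|^2$ (see \cite[II.2]{GZ}). Furthermore
\[
g_s(x)=c(s)\,2Q_s(1+2x)+O(x^{-2})
\]
uniformly for $0\le s\le1$ and $x\ge1$, with $c$ continuous and $c(0)=1$. At $s=0$ we have $g_0(x)=2Q_0(1+2x)$ for all $x>0$. Since $\phi''$ has degree zero, it follows that
\[
\lim_{s\to0^+}\sum_\gamma\phi''(\gamma)g_s(|\nu(x^{-1}\gamma)|)=-2\log|\sigma f''(x\cdot0)|+\text{constant}.
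\]
Applying $\phi'$ removes the constant. The terms with $\gamma\in E$ then contribute $-2r\log|x\cdot0|$. Letting $x\to1$ gives (\ref{Elead}).

\emph{The $p$-adic case.} We first write $f''$ as a product. Let $e=\binom01$, and let $[\ ,\ ]$ be the determinant pairing. By (\ref{Ematrix}),
\begin{equation}\label{Ebracket}
\lg[xe,\gamma e]=\tfrac12\lg\nu(x^{-1}\gamma).
\end{equation}
The function $x\mapsto\#(\Gamma\cap xD)$ is killed by $\phi''$. Hence $\sum_{\gamma\in B^1\cap xD}\phi''(\gamma)=0$ for each coset $xD$. So
\[
f_x(z)=\prod_{\gamma\in B^1\cap xD}[\tilde z,\gamma e]^{\phi''(\gamma)}
\]
is a rational function of $z$, independent of the vector $\tilde z$ that represents $z$. In the coordinate $z'=x^{-1}z$ it is a constant times a product of factors $(1-c/z')^{\pm1}$ with $|c|\le|p|$. Thus $|f_x|$ is constant outside the open disc $|z'|<1$, which lies in $\Omega$. On $|z'|\ge1$, the ratio of two values of $f_x$ is $1+O(|1/z_1'-1/z_2'|)$, uniformly in $x$.

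As $x\to\infty$ in $\cG$, the image under $x^{-1}$ of any affinoid of $\Omega$ shrinks towards the boundary, and its diameter tends to $0$. So for a point $z_*\in\cG\cdot0$ outside the divisor, the product
\[
\Theta(z)=\prod_{x\in\cG/D}f_x(z)/f_x(z_*)
\]
converges to a meromorphic function on $\Omega$ with the same divisor as $f''$. On the Bruhat--Tits tree, viewed as the skeleton of $\Omega$, the function $|\Theta|$ is constant. The function $|f''|$ is bounded there, because $\Gamma$ is cocompact. By the maximum principle $f''/\Theta$ is a bounded holomorphic function on $\Omega$, hence a constant. So $\Theta$ is $\Gamma$-invariant and $f=\phi'\Theta$.

The values of $\Theta$ on $\cG\cdot0$ lie in $E_v(\beta)$. For $x\cdot0$ outside the divisor, put
\[
\delta_k(x)=\lg\Theta(x\cdot0)-\sum_{\gamma\in B^1\cap x\Xi_k}\phi''(\gamma)\lg[xe,\gamma e].
\]
This is left $\Gamma$-invariant. Grouping the terms by cosets of $D$ gives
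\[
\delta_k(x)=\sum_{x'D\not\subset x\Xi_k}\lg\frac{f_{x'}(x\cdot0)}{f_{x'}(z_*)}-\sum_{x'D\subset x\Xi_k}\lg f_{x'}(z_*).
\]
This expression extends $\delta_k$ continuously to $\cG$. The first sum tends to $0$ as $k\to\infty$, and the second depends only on $xD$. So $\delta_k(xc)-\delta_k(x)\to0$ for $c\in D$.

Let $\delta_k^0$ be the function on $\Gamma\backslash\cG/D$ that agrees with $\delta_k$ on a fixed set of representatives. Then $\delta_k-\delta_k^0\to0$ pointwise, and $\phi'\delta_k^0=0$. Therefore $(\phi'\delta_k)(1)\to0$. On the other hand, for $x\in D$ outside the divisor,
\[
(\phi'\delta_k)(x)=\lg\sigma f(x\cdot0)-\sum_{\gamma\in B^1\cap\,\Xi_k}\phi(\gamma)\lg[xe,\gamma e].
\]
As $x\to1$, the terms with $\gamma\in E$ contribute $r\lg(x\cdot0)+o(1)$ to the sum. Letting $x\to1$ and then $k\to\infty$, and using (\ref{Ebracket}), we obtain (\ref{Elead}).
\end{proof}

\subsection{Finishing the height formula}\label{Sfinish}

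The next proposition is proved in \S\ref{Scomp}.

\begin{proposition}\label{Pkernel}
There are a $\Q$-linear map $(F_\infty,F_p):\cH\to\Lambda$ and a $\Q_p$-linear form $Z$ on $\cH\otimes\Q_p$ with the following properties. The form $Z$ vanishes on a nonzero ideal. For all $\phi$ in some nonzero ideal of $\cH$,
\begin{align*}
F_\infty(\phi)+r(\phi)\mathbf L_\infty-d\,G_\infty(\phi)&=0,\\
F_p(\phi)+r(\phi)\mathbf L_p-d\,G_p(\phi)&=Z(\phi).
\end{align*}
\end{proposition}

\begin{theorem}\label{Tnearby}
If $\Phi_1\setminus\Phi_2=\{\tau\}$, then $\bn(\Phi_1,\tau)+\bn(\Phi_2,\bar\tau)\equiv\mathbf L/d\pmod\Lambda$.
\end{theorem}

\begin{proof}
Let $I$ be a nonzero ideal of $\cH$ on which Propositions \ref{Pgreen} and \ref{Pkernel} both hold. For $\phi\in I$, put
\[
X(\phi)=(F_\infty(\phi),F_p(\phi))-d\bigl(\mathbf G(\phi)-r(\phi)\bn\bigr)\in\Lambda .
\]
Its real component is $r(\phi)(dn_\infty-\mathbf L_\infty)$. Since $r(I)\ne0$ and $\Lambda$ injects into $\R$, there is a $\lambda\in\Lambda$ with $\lambda_\infty=dn_\infty-\mathbf L_\infty$, and $X(\phi)=r(\phi)\lambda$ for all $\phi\in I$. The second identity of Proposition \ref{Pkernel} becomes
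\[
Z(\phi)=r(\phi)\,(\lambda_p-dn_p+\mathbf L_p).
\]
By linearity this holds on $I\otimes\Q_p$. The left side vanishes on a nonzero ideal contained in $I\otimes\Q_p$, and $r$ does not. Hence $d\bn-\mathbf L=\lambda$.
\end{proof}

\begin{theorem}\label{Tmain}
Let $E$ be a CM field, and let $p$ be a prime such that no prime of $F$ above $p$ splits in $E$. Then
\[
\frac1{2^d}\sum_\Phi h_p(\Phi)=-\frac12\frac{L_p'(0)}{L_p(0)}-\frac14\log_p(d_{E/F}d_F).
\]
\end{theorem}

\begin{proof}
The pairs $(\Phi,\tau)$ with $\tau\in\Phi$ fall into $d\,2^{d-1}$ couples as in Theorem \ref{Tnearby}. So by Lemma \ref{Lsplit},
\[
\frac1{2^d}\sum_\Phi\bigl(h_\infty(\Phi),h_p(\Phi)\bigr)+\frac12\mathbf L\in\Lambda .
\]
By (\ref{Ereal}), the real component of this element is $-\frac14\log(d_{E/F}d_F)$. Its $p$-adic component is therefore $-\frac14\log_p(d_{E/F}d_F)$.
\end{proof}

\begin{corollary}\label{Cweyl}
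Suppose in addition that $\mathrm{Gal}(\Qb/\Q)$ acts transitively on the CM types of $E$. Then every abelian variety $A$ of dimension $d$ with an action of $O_E$ satisfies
\[
h_p(A)=-\frac12\frac{L_p'(0)}{L_p(0)}-\frac14\log_p(d_{E/F}d_F).
\]
\end{corollary}

\begin{proof}
Definition (\ref{Eheight}) is invariant under Galois conjugation of $A$, so all the $h_p(\Phi)$ are equal.
\end{proof}

\begin{remark}
The constants can be checked against the classical formulas. Take $E=\Q(i)$, $p\equiv3\pmod4$, the form $\omega=dx/y$ on $y^2=1-x^4$, and $J$ the Frobenius endomorphism. The complex period is $|\langle\omega,\bar\omega\rangle|=\frac12\Gamma(\frac14)^2/\Gamma(\frac34)^2$, whose logarithm is $\mathbf L_\infty+\log2$. Up to a root of unity, the Frobenius matrix gives $\langle\omega,J^*\omega\rangle=\frac p2\Gamma_p(\frac14)/\Gamma_p(\frac34)$. By \cite{FG}, its logarithm is $\mathbf L_p+\log_p2$.
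\end{remark}

\section{Computations}\label{Scomp}

This section proves Proposition \ref{Pkernel}. Automorphic forms are on $\SL_2(\A)$, with $\A=\A_F$, and are taken with the standard additive character.

\subsection{Eisenstein series}\label{Seis}

Let $\chi$ be an idele class character of $F$ of one of two kinds. Either $\chi=|\cdot|^s$, or $\chi$ has finite order, is trivial at infinity and is unramified outside $p$. In the second case we put $s=0$. Fix $k_0\ge0$ so that, for each $v\in S$, every element $a+b\bj$ of the compact group $\B_v^1$ has $a\in p^{-k_0}O_{E_v}$. Let $k\ge k_0$. Put $\fa_\fl=p^{-2k}O_\fl$ for $\fl\in S$, and $\fa_\fl=\bj^2O_\fl$ for $\fl\in T\setminus S$.

Normalize multiplicative measures by $\mathrm{vol}(O_\fl^\times)=1$, and by $d^\times t=dt/2|t|$ at real places. Define a Schwartz function $\Psi$ on $\A^2$ by
\[
\Psi_v=
\begin{cases}
(x_1+x_2)e^{-\pi(x_1^2+x_2^2)}&v\text{ real},\\
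1_{O_v}\otimes1_{O_v}&v\notin T\text{ finite},\\
\bigl(1_{U_v}\otimes1_{\fa_v}+\epsilon_v\,1_{\fa_v}\otimes1_{U_v}\bigr)/2\,\mathrm{vol}(U_v)&v\in T.
\end{cases}
\]
Here $U_v\subset O_v^\times$ is an open subgroup on which $\eta\chi$ is trivial. Let $\SL_2(\A)$ act on $\Psi$ by the Weil representation of the quadratic form $x_1x_2$. Let $\cE$ be the Eisenstein series with character $\eta\chi$ attached to the partial Fourier transform of $\Psi$. It has parallel weight one. By Poisson summation, its Fourier coefficient of index $\nu\ne0$ and its constant term are
\[
\int_{\A^\times}(g\Psi)(t,\nu/t)\,\eta\chi(t)\,d^\times t,\qquad
\int_{\A^\times}(g\Psi)(t,0)\,\eta\chi(t)\,d^\times t+\int_{\A^\times}(g\Psi)(0,t)\,\eta\chi^{-1}(t)\,d^\times t .
\]
The last two are Tate integrals, defined by analytic continuation.

We evaluate these at a point of the Hilbert half space with imaginary part $y=(y_v)$, and remove the usual holomorphic exponential. The coefficient of index $\nu\neq0$ is then $\prod_vW_v(\nu)$, where at finite places
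\begin{equation}\label{EW}
W_\fl(\nu)=\sum_{i=0}^{\ord_\fl\nu}\eta\chi(\fl)^i\quad(\fl\notin T),\qquad
W_\fl(\nu)=1_{\fa_\fl}(\nu)\,\frac{1+\epsilon_\fl\,\eta_\fl\chi_\fl(\nu)}2\quad(\fl\in T).
\end{equation}
At a real place, the substitution $t=\sqrt{|\nu|}\,e^u$ gives
\[
W_v(\nu)=e^{2\pi\nu y}\sqrt{y|\nu|}\,|\nu|^{s/2}\bigl(K_{\frac{1+s}2}+\mathrm{sgn}(\nu)K_{\frac{1-s}2}\bigr)(2\pi|\nu|y).
\]
At $s=0$ this is $1$ for $\nu>0$ and $0$ for $\nu<0$. In the latter case its derivative is $\frac12E_1(4\pi|\nu|y)$, where $E_1(x)=\int_1^\infty e^{-xt}dt/t$. This follows from $K_{1/2}(x)=\sqrt{\pi/2x}\,e^{-x}$ and $\partial_\mu K_\mu(x)|_{\mu=1/2}=\sqrt{\pi/2x}\,e^xE_1(2x)$.

By (\ref{Esign}), the constant term is
\begin{equation}\label{Econst}
2^{-|T|}\Bigl(L^T(0,\eta\chi)\prod_{v\mid\infty}R(s,y_v)-L^T(0,\eta\chi^{-1})\prod_{v\mid\infty}R(-s,y_v)\Bigr),
\end{equation}
where $R(s,y)=\frac12y^{-s/2}\pi^{-(1+s)/2}\Gamma(\frac{1+s}2)$. We have $R(0,y)=\frac12$, and the logarithmic derivative of $R$ at $s=0$ is $-\frac12(\log4\pi y+\gamma_0)$, with $\gamma_0$ Euler's constant. Put
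\[
M=2^{1-|T|-d}L^T(0,\eta)\in\Q^\times .
\]

For $\nu\in F^\times$, let $\Diff(\nu)$ be the set of places $v$ with $\eta_v(\nu)\ne\epsilon_v$. By (\ref{Esign}) it has odd cardinality. At $\chi=1$ the factor $W_v(\nu)$ vanishes for each $v\in\Diff(\nu)$, so $\cE$ vanishes. By Hasse's norm theorem, $\nu$ is the reduced norm of an element of $Ej\subset B_\sigma$ if and only if $\Diff(\nu)=\{v(\sigma)\}$.

The next lemma is the case of the Siegel--Weil formula that we need. From now on an integer $n\geq0$ is given, and $W_\fq(\nu)$ is replaced by $W_\fq(\varpi^{2n}\nu)$.

\begin{lemma}\label{LSW}
Suppose $\Diff(\nu)=\{v(\sigma)\}$. Then at $\chi=1$,
\[
\prod_{\fl\notin S}W_\fl(\nu)=M\cdot\av_\xi\#\{x\in Ej:\ N(x)=\nu,\ x\in\fq^{-n}\hat O_E\,\xi\bj\text{ away from }p\},
\]
where the product is over finite primes.
\end{lemma}

\begin{proof}
The solutions of $N(x)=\nu$ form one orbit $E^1x_0$. Let $h^1$ be the number of classes $\xi$. By unfolding, the mean on the right is $\mu_E/h^1$ times the number of $\xi\in\hat E^1/\hat O_E^1$ for which $x_0$ satisfies the lattice condition. This number is a product of local counts, and by (\ref{EW}) the count at $\fl$ is $W_\fl(\nu)$. So we must show that $h^1/\mu_E=M$.

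Form $\cE$ at $\chi=1$, but with all $\epsilon_\fl=1$ and all $\fa_\fl=O_\fl$. It is a holomorphic form of weight one with constant term $M$. By the same count, its other coefficients are those of $h^1/\mu_E$ times the mean of the theta series of the ideals $\xi O_E$. The difference of these two forms is a constant of weight one, so it is zero.
\end{proof}

Let $\theta$ be the theta series of the lattice $p^{-k}O_E$ with the form $N$, and put
\[
\cK=\theta\cdot\cE .
\]
This has parallel weight two and is invariant under $\SL_2(O_\fq)$, so $\cH$ acts on it. For such a form $f$, let $c(m,n;f)$ be $q^{2n}$ times the Fourier coefficient of index $m$ of the translate of $f$ by $\mathrm{diag}(\varpi^n,\varpi^{-n})$. Put $c_n(f)=c(1,n;f)$, so that $c_{-1}=0$. The usual coset representatives give
\[
c_0(\phi_1f)=c_1(f),\qquad c_n(\phi_1f)=c_{n+1}(f)+qc_n(f)+q^2c_{n-1}(f)\quad(n\ge1).
\]
Comparison with (\ref{Ehecke}) shows that $c_n(f)=c_0(\phi_nf)$. The diagonal matrix acts on both Schwartz functions by scaling, so
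\begin{equation}\label{Ecoeff}
c_0(\phi_n\cK)=\chi(\fq)^{-n}\sum_{\substack{a\in p^{-k}\fq^{-n}O_E\\ N(a)\ne1}}\ \prod_vW_v(1-N(a))\ +\ \mu_E\,\cE_{0,n}.
\end{equation}
Here $\cE_{0,n}$ is (\ref{Econst}) with its two terms multiplied by $\chi(\fq)^{-n}$ and $\chi(\fq)^n$ respectively.

Let $\cK'_\infty$ be the derivative of $\cK$ at $s=0$ along $\chi=|\cdot|^s$, with $k=k_0$.

For the $p$-adic derivative, let $\chi_X$ be the idele class character with values in $\Z_p[[X]]^\times$ that is trivial at infinity and satisfies
\[
\chi_X(\fl)=(1+X)^{-\log_p(N\fl)/2p}\quad(\fl\notin S),\qquad
\chi_X(t)=(1+X)^{\log_p(N_{F_v/\Q_p}t)/2p}\quad(t\in F_v^\times,\ v\in S).
\]
For $\zeta$ a root of unity of $p$-power order, $\chi_{\zeta-1}$ has finite order, and the corresponding $\cK$ is holomorphic. We fix $\C\cong\Qb_p$. By Deligne--Ribet \cite{DR}, the values $L^T(0,\eta\chi_{\zeta-1})$ are interpolated by a quotient of two elements of $\Z_p[[X]]$ whose denominator does not vanish at $0$. At $X=e^{2ps}-1$ this quotient is $L_p^T(s)$. So all the coefficients $c(m,n;\cK)$ are interpolated. Let $\cK'_{p,k}$ be the array of their derivatives at $s=0$ along $X=e^{2ps}-1$.

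\begin{lemma}\label{Lderiv}
There is a linear map $(F_\infty,F_p):\cH\to\Lambda$, independent of $k$, such that for all $\phi\in\cH$
\begin{align*}
\frac{c_0(\phi\cK'_\infty)}M&=F_\infty(\phi)+r(\phi)\Bigl(\mathbf L_\infty-\frac12\sum_{v\mid\infty}(\log4\pi y_v+\gamma_0)\Bigr)\\
&\qquad+\frac d2\av_{\sigma,\xi}\sum_{\gamma\in B^1\setminus E}\phi^\xi(\gamma)E_1\bigl(4\pi|\nu(\gamma)|_{v(\sigma)}\,y_{v(\sigma)}\bigr),\\
\frac{c_0(\phi\cK'_{p,k})}M&=F_p(\phi)+r(\phi)\mathbf L_p-\frac d2\av_{\sigma,\xi}\sum_{\gamma\in(B^1\cap\,\Xi_k)\setminus E}\phi^\xi(\gamma)\lg\sigma\nu(\gamma).
\end{align*}
The first mean is over complex $\sigma$ and the second over $p$-adic $\sigma$.
\end{lemma}

\begin{proof}
We may take $\phi=\phi_n$, so that $r(\phi)=\mu_E$. Differentiate (\ref{Ecoeff}). The last term contributes $M\mu_E$ times the sum of $n\log_wq$, the logarithmic derivative of $L^T$ or $L_p^T$, and, for $w=\infty$, the logarithmic derivatives of the $R(s,y_v)$. The pair of logarithmic derivatives of $L^T$ and $L_p^T$ is congruent to $\mathbf L$ modulo $\Lambda$. Indeed, an inert prime $\fl\in T$ contributes $-\frac12\log_wN\fl$, and for $\fl\in S$ this is $0$ when $w=p$.

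In the sum over $a$, put $\nu=1-N(a)$. Only terms in which $\Diff(\nu)$ is a single place contribute. If a place $v\in S$ is not in $\Diff(\nu)$, then $a$ is the first component of an element of $\B_v^1$. By the choice of $k_0$, the conditions on $a$ and $\nu$ at $v$ then hold automatically, and $W_v(\nu)=1$ at $\chi=1$. There are four cases.

If $\Diff(\nu)=\{\fl\}$ with $\fl\notin S$ finite, then $\nu$ is totally positive. There are finitely many such terms, and they do not depend on $k$. By (\ref{EW}), each contributes $c\log_wN\fl$, with the same rational number $c$ for both values of $w$.

If $\Diff(\nu)=\{v\}$ with $v\in S$ and $w=\infty$, we get finitely many rational multiples of $\log p$. Since $(\log p,0)\in\Lambda$, all the correction terms found so far form an element of $\Lambda$. We define $(F_\infty,F_p)(\phi_n)$ to be this element divided by $M$.

If $\Diff(\nu)=\{v\}$ with $v$ real, there is a contribution only for $w=\infty$. The derivative of $W_v$ is $\frac12E_1(4\pi|\nu|_vy_v)$. For any $\sigma$ above $v$, Lemma \ref{LSW} turns the sum over $a$ into $M$ times the mean over $\xi$ of a sum over $\gamma=a+x\in B_\sigma^1\setminus E$, weighted by $\phi_n^\xi(\gamma)$. The embeddings above $v$ form a proportion $1/d$ of all complex $\sigma$.

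If $\Diff(\nu)=\{v\}$ with $v\in S$ and $w=p$, then the derivative of $W_v$ is
\[
-\tfrac12\,1_{\fa_v}(\nu)\log_pN_{F_v/\Q_p}(\nu)=-\tfrac12\,1_{\fa_v}(\nu)\,[F_v:\Q_p]\lg\sigma\nu
\]
for any $\sigma$ above $v$. The conditions on $a$ and $\nu$ at $v$ both say that $\gamma\in\Xi_k$. We apply Lemma \ref{LSW} again. The embeddings above $v$ form a proportion $[F_v:\Q_p]/d$ of all $p$-adic $\sigma$.
\end{proof}

\subsection{Holomorphic and ordinary projections}\label{Sproj}

For a function $c(y)$, put
\[
\Pi_s(c)=\int_{\R_{>0}^d}c(y)\prod_{v\mid\infty}(4\pi y_v)^se^{-4\pi y_v}\,4\pi\,dy_v .
\]

\begin{lemma}\label{Lhol}
For all $\phi$ in some nonzero ideal of $\cH$, we have $\lim_{s\to0^+}\Pi_s(c_0(\phi\cK'_\infty))=0$.
\end{lemma}

\begin{proof}
Let $f$ be a smooth, rapidly decreasing form of parallel weight two. Then $\lim_{s\to0^+}\Pi_s(c_0(f))$ is the first coefficient of the orthogonal projection of $f$ to the holomorphic cusp forms. This is the holomorphic projection formula, proved with Poincar\'e series; see \cite[IV.6]{GZ} and \cite[Chapter 6]{YZZ}.

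The product of the constant terms of $\theta$ and $\cE$ is a sum of two vectors in the representations induced, without normalization, from $|\cdot|^{2\pm s}$. Each is an eigenvector of $\phi_1$, with eigenvalue $\deg\phi_1$ at $s=0$. So $(\phi_1-\deg\phi_1)^2$ kills the derivative of this product. On Siegel sets, $\cK'_\infty$ differs from that derivative by a rapidly decreasing function. Hence $(\phi_1-\deg\phi_1)^2\cK'_\infty$ is rapidly decreasing. Its projection lies in a finite dimensional space of cusp forms, on which the eigenvalues of $\phi_1$ are algebraic. This space is killed by a nonzero element of $\cH$, and projection commutes with $\cH$.
\end{proof}

\begin{lemma}\label{Lord}
There is a sequence $k_i\to\infty$ such that $Z(\phi)=M^{-1}\lim_ic_0(\phi\cK'_{p,k_i})$ exists for all $\phi\in\cH\otimes\Q_p$. The form $Z$ vanishes on a nonzero ideal.
\end{lemma}

\begin{proof}
We follow the arguments of Hida \cite{Hi} and Wiles \cite{Wi}. Take $k=k_0$. Choosing one of the two summands of $\Psi_v$ for each $v\in S$ writes $\cK$ as a sum of $2^{|S|}$ terms $\cK_\iota$. At $\chi=\chi_{\zeta-1}$, each $\cK_\iota$ is a holomorphic form of weight two whose level away from $p$ is independent of $\zeta$. Let $\mathfrak d$ be the different of $F$. For $v\in S$ and $\rho$ large, $\cK_\iota$ transforms under
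\[
I_v(\rho)=\Bigl\{\begin{pmatrix}a&b\\c&a'\end{pmatrix}\in\SL_2(F_v):a,a'\in O_v^\times,\ b\in p^{2k_0}\mathfrak d_v^{-1},\ c\in p^\rho\mathfrak d_v\Bigr\}
\]
by $\chi_v(a)^{\pm1}$, with a sign that depends only on $\iota$ and $v$. Indeed, $\theta$ transforms by $\eta_v(a)$, and the two summands of $\Psi_v$ give $\eta_v\chi_v^{\mp1}(a)$. Let $V_\iota(\zeta)$ be the union over $\rho$ of the spaces of holomorphic forms of weight two with these properties. Such a form is determined by its array $c(m,n)$, with $m$ totally positive.

For a suitable $b\geq1$, depending only on the level away from $p$, the operator $U:c(m,n)\mapsto c(p^{2b}m,n)$ is a power of the usual Hecke operator for $\mathrm{diag}(p,p^{-1})$ at $p$. The dimension of the $U$-ordinary part of $V_\iota(\zeta)$ is bounded independently of $\zeta$. To see this, embed the forms of level $\rho$ in the degree $d$ cohomology of their congruence subgroup, with coefficients in the nebentypus. The rank of the ordinary part of this cohomology is at most the dimension of the ordinary part with coefficients reduced modulo $\zeta-1$. There the nebentypus is trivial, and a power of $U$ lowers $\rho$ to a fixed value.

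Let $\cM_\iota$ be the module of arrays with entries in $\Z_p[[X]]$ that specialize into $V_\iota(\zeta)$ for every $\zeta$. It is stable under $U$ and $\phi_1$, which commute. There is an $h\in\Z_p[[X]]$ with $h(0)\ne0$ such that $h\cK_\iota\in\cM_\iota$ for all $\iota$. The limit $\mathbf e=\lim_iU^{i!}$ exists on each specialization. Since $\Z_p[[X]]$ is compact, it exists entrywise on $\cM_\iota$.

A nonzero power series vanishes at only finitely many $\zeta-1$. So the dimension bound also bounds the rank of $\mathbf e\cM_\iota$. Choose a maximal independent family in it, and a nonzero maximal minor of that family. By Cramer's rule, multiplication by the minor embeds $\mathbf e\cM_\iota$ in the span of the family. So $\mathbf e\cM_\iota$ is finitely generated. Hence the spaces $(\mathbf e\cM_\iota/X^2\mathbf e\cM_\iota)\otimes\Q$ are finite dimensional over $\Q_p$, and a nonzero ideal of $\cH\otimes\Q_p$ kills all of them.

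For $\phi$ in this ideal, the derivative of $\phi\,\mathbf e(h\cK)$ at $X=0$ is zero. Since $\cK$ vanishes at $X=0$, this says that $\phi\,\mathbf e\cK'_{p,k_0}=0$. Finally, substitute $a\mapsto p^{b}a$ in the Fourier expansion. The factors $W_\fl$ with $\fl\notin S$ are invariant under $\nu\mapsto p^2\nu$, and $\eta_v\chi_v(p^2)=1$ for $v\in S$. So $c_n(U^i\cK'_{p,k_0})=c_n(\cK'_{p,k_0+bi})$. With $k_i=k_0+b\cdot i!$, we get $Z(\phi)=M^{-1}c_0(\phi\,\mathbf e\cK'_{p,k_0})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pkernel}]
Let $\phi$ lie in the ideals of Proposition \ref{Pgreen} and Lemma \ref{Lhol}. Apply $\Pi_s$ to the first formula of Lemma \ref{Lderiv}, and use
\[
\int_0^\infty(\log y+\gamma_0)e^{-y}dy=0,\qquad\int_0^\infty E_1(xy)\,y^se^{-y}dy=\Gamma(1+s)g_s(x).
\]
The sum over $\gamma$ converges absolutely for $s>0$, because the support of $\phi^\xi$ contains $O(x)$ elements of $B^1$ with $|\nu(\gamma)|\le x$. Letting $s\to0^+$ gives the first identity. The second is the limit along $k=k_i$ of the second formula of Lemma \ref{Lderiv}, with $Z$ as in Lemma \ref{Lord}.
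\end{proof}

\end{document}
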